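# Domain walls in a three-dimensional random field: the creep law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the motion of a two-dimensional elastic wall through a three-dimensional random field, under a small driving force $f$. We show that, at every positive temperature and for every strength of the field, the velocity of the wall is $\exp(-f^{-1+o(1)})$ as $f\downarrow0$. This is the creep law, with the exponent predicted for random field disorder. Both bounds hold up to powers of $\log(1/f)$ in the exponent. Without force, the displacement at time $t$ is at most $(\log t)^{1/2+o(1)}$. The analysis carries the localization of a wall by the field, found by Cassandro, Orlandi, Picco and Vares [7] in dimension one, to the dynamics in dimension three.

**Key Words and Phrases:** random field, interface, creep, metastability, random environment.

## 1 Introduction

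We consider the wall between the two phases of a three-dimensional ferromagnet in a random field. The wall is described by a height function. It has an elastic energy, it feels the field at its own position, and it is subject to thermal noise and to a constant force. This is the standard effective model for the dynamics of random field systems [5], also known as the quenched Edwards–Wilkinson equation.

In dimension one a wall is a point, and the sum of the fields gives it a Brownian potential. For the random field Kac model it was proved in [7] that the walls sit at the extrema of this potential; see also [23]. A point diffusing in such a potential moves logarithmically slowly [26]. In dimension three the two phases survive a weak field [4], [11], and each column of the wall has a Brownian potential of its own. The wall is expected to move by thermal activation over barriers that grow with the length scale [27].

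The size of these barriers is predicted by a scaling argument. Moving a piece of wall of side $\ell$ by $w$ costs an elastic energy $w^2$ and gains $(w\ell^2)^{1/2}$ from the field. The two balance at $w=\ell^{2/3}$ [16], where both equal $\ell^{4/3}$. The work $fw\ell^2$ of the force overcomes this energy when $\ell\ge f^{-3/4}$. If barriers scale like these static energies, the velocity should satisfy
$$\log(1/v)\approx f^{-1}.\tag{1.1}$$
This is the creep law [18], [22], [14]. It has been derived by functional renormalization [8], and its random bond version is observed in magnetic films [21].

The rigorous theory has so far concerned equilibrium or zero temperature. The rigidity of disordered interfaces in higher dimension is proved in [3], [1]. The exponents of minimal surfaces, including those in a Brownian potential, are studied in [9], [10]. For the zero temperature dynamics, pinning by obstacles is proved in [12], and positive velocity in [13], [2]. To our knowledge, no creep law has been proved for an extended interface.

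In the present work we prove (1.1), up to logarithms, at all temperatures.

The main problem in the upper bound on the velocity is that a barrier in one place does not stop the wall, which can go around it. We construct a metastable state directly. We find boxes, called traps, that the wall avoids whatever small forces act on it, and we put a backward force inside the traps. This force changes the Gibbs measure, since the wall pays for every trap it has passed. It does not change the dynamics for a very long time, since the wall is never inside a trap. The traps must work for all the relevant boundary conditions, and for this we need a regularity theory for the profiles.

The lower bound raises two other problems. One must show that the barriers are not much larger than the static energies, which we do by a Poincaré inequality. One must also show that rare deep barriers do not slow down the infinite wall, which we do by an induction on scales.

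The paper is organized as follows. Section 2 contains the model and the results. Section 3 contains the equilibrium estimates. In Section 4 we prove the regularity of the profiles and construct the traps. In Section 5 we deduce the theorems from two finite volume statements, which are proved in Sections 6 and 7.

## 2 Description of the model and main results

Let $(W_x)_{x\in\mathbb Z^2}$ be independent white noises on $\mathbb R$. We call $W_x$ the column at $x$. Fix $\theta>0$ and a smooth $\rho\ge0$, supported in $[-1,1]$, with $\int\rho=1$. The random field and its potential are
$$F_x(y)=\theta\int\rho(y-z)\,W_x(dz),\qquad V_x(y)=-\int_0^yF_x(z)\,dz.\tag{2.1}$$
At inverse temperature $\beta\in(0,\infty)$ and force $f\ge0$, the heights evolve by
$$d\varphi_x=\big(\Delta\varphi_x+F_x(\varphi_x)+f\big)\,dt+\sqrt{2/\beta}\,dB_x.\tag{2.2}$$
Here $\Delta\varphi_x=\sum_{x'\sim x}(\varphi_{x'}-\varphi_x)$, and the $B_x$ are independent Brownian motions, independent of the field. In finite volume (2.2) has a unique global solution, because $F_x$ is smooth and grows sublinearly.

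Let $\varphi^N$ be the solution on the torus $(\mathbb Z/N\mathbb Z)^2$ with $\varphi^N(0)=0$. We write $\mathbb P$ and $\mathbb E$ for the joint law of the field and the noise. The upper and lower velocities of the infinite wall are
$$v^+(f)=\limsup_{t\to\infty}\limsup_{N\to\infty}\frac{\mathbb E\varphi_0^N(t)}t,\qquad v^-(f)=\liminf_{t\to\infty}\liminf_{N\to\infty}\frac{\mathbb E\varphi^N_0(t)}t.$$

Our main result is the following.

**Theorem 2.1.** *For all $\beta,\theta>0$ there is $f_0>0$ such that, for $0<f\le f_0$,*
$$\exp\Big(-\frac{\log^{15}(1/f)}{f}\Big)\le v^-(f)\le v^+(f)\le\exp\Big(-\frac1{f\log^{8}(1/f)}\Big).\tag{2.3}$$

The next result describes finite times. Set
$$\tau=\tau(f)=\exp\big(f^{-1}\log^{-7}(1/f)\big).$$

**Theorem 2.2.** *For $0<f\le f_0$, for $N$ large depending on $f$, and for all $t\ge0$,*
$$\mathbb E\max(\varphi_0^N(t),0)\le f^{-1/2}\log(1/f)\,(1+t/\tau).\tag{2.4}$$
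*For $f=0$ and all large $t$,*
$$\limsup_{N\to\infty}\mathbb E|\varphi^N_0(t)|\le(\log t)^{1/2}(\log\log t)^5.\tag{2.5}$$

**Remark.** The powers of the logarithms are not optimal. We work with the effective model (2.2) and do not derive it from a spin system. The dimension of the wall enters the proof through planar crossings, the small capacity of a small square, and the small cost of cutting a square into four.

**Notation.** Constants $c,C$ may depend on $\beta,\theta,\rho$. Distances and $\|\cdot\|$ are in the sup norm. We set $Q(z,r)=\{x:|x-z|<r\}$, a square of side $2r$, and $\bar Q(z,r)=\{x:|x-z|\le r\}$. We omit $z$ when $z=0$.

For finite $U$, let $\partial U$ be its outer boundary and $G_U$ the inverse of $-\Delta$ with zero boundary condition. Let $\mathcal E(\varphi,\psi)=\sum\nabla\varphi\nabla\psi$, the sum being over the edges that meet $U$. We use the standard estimates on planar Green functions, capacities and harmonic functions [20].

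Given a boundary condition $b$ and a bounded extra force $g_x(y)$, the Gibbs measure $\mu_U^{b,g}$ has density proportional to
$$\exp\Big(-\beta\Big[\tfrac12\mathcal E(\varphi,\varphi)+\sum_{x\in U}V_x(\varphi_x)-\sum_{x\in U}\int_0^{\varphi_x}g_x(y)\,dy\Big]\Big),\qquad\varphi=b\text{ on }\partial U.$$
For smooth $g$ it is reversible for (2.2) in $U$, with $g$ in place of $f$.

## 3 Probabilistic estimates

Two properties will be used constantly.

*Monotonicity.* The measure $\mu^{b,g}_U$ is stochastically increasing in $b$ and $g$ [24]. Solutions of (2.2) with the same noise are increasing in the initial condition, the boundary condition and the force.

*Shear.* For a deterministic function $u$, the potential $V^u_x(y)=V_x(u_x+y)-V_x(u_x)$ has the same law as $V$. The substitution $\varphi=u+\xi$ changes $V$ into $V^u$, changes $b$ into $b-u$, and adds $\Delta u$ to the force. This holds both for the measure and for the dynamics.

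The next lemma compares free energies in two environments with the same law, as in [11], [9].

**Lemma 3.1.** *Let $m$ be a deterministic finite measure on $\{\xi\in\mathbb R^U:\|\xi\|\le H\}$, and let*
$$\Phi(u)=\beta^{-1}\log\int e^{-\beta\sum_xV_x(u_x+\xi_x)}\,m(d\xi).$$
*If $\|u\|,\|u'\|\le H$ and $u=u'$ outside $D$, then*
$$\mathbb P\big(|\Phi(u)-\Phi(u')|>t\big)\le4e^{-ct^2/(H|D|)}.$$

*Proof.* Condition on the columns outside $D$. By shear, and since $V_x(u_x)$ is centered, $\Phi(u)$ and $\Phi(u')$ have the same conditional mean. The variable $V_x(y)$ is a linear functional of $W_x$ of norm at most $\theta|y|^{1/2}$. Hence both free energies are Lipschitz functions of the columns in $D$, with constant $\theta(2H|D|)^{1/2}$. Apply Gaussian concentration. ∎

We now bound the heights at positive temperature. The use of shears along Green functions follows the zero temperature arguments of [9], [10].

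**Proposition 3.2.** *Let $Q$ be a square of large side $L$, let $\mu=\mu_Q^{0,0}$, and set $\varphi=0$ outside $Q$.*

*(a) If $H\ge L^{2/3}$, then outside an event of probability $Ce^{-cH^3/L^2}$,*
$$\mu(\|\varphi\|>H)\le e^{-cH^2/\log^2L}.$$

*(b) Outside an event of probability $e^{-\log^2L}$,*
$$\mu\big(|\varphi_x-\varphi_y|\le C|x-y|^{1/2}L^{1/6}\log^{3/2}L\ \text{ for all }x,y\big)\ge1-e^{-cL^{1/3}}.$$

*Proof.* Let $\varphi^D$ be harmonic in $D$ and equal to $\varphi$ outside $D$. Call $(y,D,D')$ a *triple of level $k$* if:

- $D\subset D'$ are intersections of $Q$ with squares of side at most $2^{k+4}$;
- $y\in Q$ and $D\supset Q\cap Q(y,2^{k-1})$, except that for $k=0$ we also allow $D=\emptyset$.

Its defect is
$$d=\varphi^D_y-\varphi^{D'}_y=\mathcal E(s_0,\varphi),\qquad s_0=G_{D'}(y,\cdot)-G_D(y,\cdot).$$
We have $0\le s_0\le C_0$ and $\mathcal E(s_0,s_0)=s_0(y)\le C_0$.

We claim that for $0<t\le H$, outside an event of probability $8\exp(-ct^4/(4^kH))$,
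$$\mu(\|\varphi\|\le H,\ |d|\ge t)\le2e^{-ct^2}.\tag{3.1}$$
Put $s=ts_0/C_0$ and $\varphi=s+\xi$. If $d\ge t$, then
$$\tfrac12\mathcal E(\varphi,\varphi)=\tfrac12\mathcal E(\xi,\xi)+\mathcal E(s,\varphi)-\tfrac12\mathcal E(s,s)\ge\tfrac12\mathcal E(\xi,\xi)+\frac{t^2}{2C_0}.$$
Take $m(d\xi)=e^{-\beta\mathcal E(\xi,\xi)/2}1_{\{\|\xi\|\le2H\}}d\xi$. Then
$$\mu(\|\varphi\|\le H,\ d\ge t)\le\exp\big(\beta[\Phi(s)-\Phi(0)-t^2/(2C_0)]\big).$$
Lemma 3.1 bounds the right side, and the case $d\le-t$ is symmetric. This proves (3.1).

(a) For a dyadic square $B$ of side $2^k$, let $B^+$ and $B^*$ be its enlargements by $2^k$ and $2^{k+1}$ on each side. Let $\hat B$ be its dyadic parent, and set $d_B=\varphi^{B^*\cap Q}-\varphi^{\hat B^*\cap Q}$. For $y\in B^+\cap Q$, the value $d_B(y)$ is a defect of level $k$. Telescoping, $\varphi_x$ is the sum of one defect of level $0$ and of $d_B(x)$ over the squares $B\ni x$.

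Set $\varepsilon_k=c_1\max\big((2^k/L)^{1/4},1/\log L\big)$. Call $(B,y)$ bad if (3.1) fails at $t=\varepsilon_kH$. By Markov's inequality, the probability that some $B^+$ contains a fraction larger than $\varepsilon_k$ of bad points is at most
$$\sum_kC(L/2^k)^3\exp\big(-c(H^3/L^2)(L/2^k)\big)\le Ce^{-cH^3/L^2}.$$
The same bound covers the extra defects of level $0$.

Off this event, suppose that $\|\varphi\|\le H$ and that each defect which is not bad is smaller than its threshold. Since $|d_B|\le2H$, the average of $|d_B|$ over $B^+$ is at most $3\varepsilon_kH$. The function $|d_B|$ vanishes outside $Q$ and is subharmonic on $B^+$, so $\max_B|d_B|\le C\varepsilon_kH$. Thus $\|\varphi\|\le Cc_1H\le H/2$ if $c_1$ is small. We have shown
$$\mu(H/2<\|\varphi\|\le H)\le L^3e^{-cH^2/\log^2L}.$$
Summing this over $2H,4H,\dots$ gives (a).

(b) Take $H=L^{2/3}\log^2L$ and $t_k=2^{k/2}L^{1/6}\log^{3/2}L$. Use (a), and use (3.1) for all triples, whose number is polynomial in $L$. Except on events of the stated sizes, all defects of level $k$ are at most $t_k$.

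Let $|x-y|\le2^k$ and $D_j=Q\cap Q(x,2^j)$. Telescoping gives $|\varphi-\varphi^{D_{k+2}}|\le Ct_k$ at $x$ and at $y$. For $j\ge k+2$, the function $\varphi^{D_j}-\varphi^{D_{j+1}}$ is harmonic in $D_j$, vanishes on $\partial Q$, and is bounded by $t_j$ on $Q(x,2^{j-1})$. By odd reflection and the gradient estimate, its values at $x$ and $y$ differ by at most $C2^{k-j}t_j$. These terms sum to at most $Ct_k$. ∎

We pass from measures to trajectories with the maximal inequality of Kipnis and Varadhan [19]. For a stationary reversible process $X$ with law $\mu$ and Dirichlet form $\mathcal D$, it states
$$P\Big(\sup_{t\le T}|G(X_t)|\ge1\Big)\le e\big(\mu(G^2)+T\mathcal D(G)\big)^{1/2}.$$
Here $\mathcal D(G)=\beta^{-1}\mu(|\nabla G|^2)$. Taking $G=\max(1-\operatorname{dist}(\varphi_x,I),0)$ gives the following.

**Lemma 3.3.** *Fix the field and a closed set $I\subset\mathbb R$. If $\mu(\operatorname{dist}(\varphi_x,I)\le1)\le p$, then the stationary process has $\varphi_x(t)\in I$ for some $t\le T$ with probability at most $C\sqrt{p(1+T)}$.*

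## 4 The regularity of the profiles and the traps

The estimates of this section hold simultaneously for all boundary conditions and all small extra forces. They will later be applied to a force that depends on the field.

**Definition 4.1.** A *test* $(Q,q,e)$ consists of a square $Q$, a deterministic function $q$ on $Q\cup\partial Q$ that is harmonic in $Q$, and a number $e>0$. A profile $\varphi$ *passes* the test if both of the following hold:

- Each $x\in Q$ with $\varphi_x<q_x-e$ is joined to $\partial Q$ by a path on which $\varphi<q+e$.
- Each $x\in Q$ with $\varphi_x>q_x+e$ is joined to $\partial Q$ by a path on which $\varphi>q-e$.

Paths are nearest neighbor paths in $Q\cup\partial Q$, and they include their endpoints.

**Lemma 4.2.** *Let $Q$ have large side $L$, let $e\ge2L^{2/3}$, and let $\gamma\ge0$ be deterministic with $\|G_Q\gamma\|\le e/2$. There is an event of probability at least $1-Ce^{-ce^3/L^2}$, determined by the columns in $Q$, on which*
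$$\mu_U^{b,g}(\varphi\text{ fails the test})\le \exp(-ce^2/\log^2L)$$
*for all $U\supset Q$, all $b$, and all $g$ with $|g_x(y)|\le\gamma_x$ on $Q$.*

On this event we call the test *$\gamma$-reliable*.

*Proof.* Apply Proposition 3.2(a) after the shears $q\pm G_Q\gamma$. On the resulting event, both measures $\mu_Q^{q,\pm\gamma}$ give $\{\|\varphi-q\|>e\}$ a mass at most $\delta=\exp(-ce^2/\log^2L)$.

Let $\mathcal K$ be the set of sites joined to $\partial Q$ by a path on which $\varphi<q+e$. Let $D=Q\setminus(\mathcal K\cup\partial\mathcal K)$. The event that $\mathcal K$ equals a given set is determined by $\varphi$ outside the corresponding $D$. Moreover $\varphi\ge q+e$ on $\partial D$.

A violation of the first condition implies the decreasing event $E=\{\varphi_x<q_x-e\text{ for some }x\in D\}$. By monotonicity its conditional probability is at most $\mu_D^{q+e,-\gamma}(E)$. On the other hand, for each fixed $D$, conditioning $\mu_Q^{q,-\gamma}$ on the heights outside $D$ gives
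$$\delta\ge\mu_Q^{q,-\gamma}\big(E,\ \varphi\le q+e\text{ on }\partial D\big)\ge(1-\delta)\,\mu_D^{q+e,-\gamma}(E).$$
So the first condition fails with probability at most $2\delta$. The second is symmetric. ∎

The next lemma is deterministic. It combines a planar argument in the spirit of Serrin [25] with harmonic approximation as in [6].

**Lemma 4.3.** *There are a power of two $\lambda\ge4$ and constants $\eta,N_0>0$ with the following property. For every large power of two $r$ and every $A>0$, there is a family $\mathcal T(r,A)$ of at most $N_0$ tests, with $e=\eta A$ and with squares in $Q(r)$ of side at least $\eta r$, such that every profile that passes them and has $|\varphi|\le A$ on $\bar Q(r)$ satisfies*
$$\operatorname{osc}_{\bar Q(r/\lambda)}\varphi\le\tfrac12\lambda^{-0.9}A.$$

*Proof.* Suppose that $m\le\varphi\le m+M$ on $\bar Q(z,s)$. For each side of this square, let $u$ be the harmonic function equal to $1$ on that side and to $0$ on the others. Then $u\ge c_0$ on $\bar Q(z,s/2)$. Consider the tests
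$$q=m-e+\tfrac M2u\quad\text{(top and bottom)},\qquad q=m+M+e-\tfrac M2u\quad\text{(left and right)}.$$

Suppose that $\varphi_x<m+c_0M/2-2e$ at some $x\in\bar Q(z,s/2)$. The bottom test gives a path from $x$ to the boundary on which $\varphi<m+Mu/2$. It must end on the bottom side, because $\varphi\ge m$ on the other sides. With the top test we obtain a vertical crossing on which $\varphi<m+M/2$.

In the same way, a point of $\bar Q(z,s/2)$ with $\varphi>m+M-c_0M/2+2e$ gives a horizontal crossing on which $\varphi>m+M/2$. The two crossings would meet. Hence on $\bar Q(z,s/2)$ the range of $\varphi$ lies in an interval of length $(1-c_0/2)M+2e$. We round the endpoints to multiples of $e$, so that only boundedly many tests are needed.

Iterate this $i$ times, starting from $s=r/4$, at centers $z$ spaced by $2^{-i}r/4$ along $\partial Q(r/2)$. Given $\lambda$, take $i$ large and then $\eta$ small. Then on $\partial Q(r/2)$ the profile is within $A/\lambda$ of one of boundedly many step functions, each bounded by $2A$.

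Let $q$ be the harmonic extension of that step function. We add the tests $q\pm(A/\lambda+e)$ on $Q(r/2)$. No path of Definition 4.1 can end on the boundary in the relevant direction, so $|\varphi-q|\le A/\lambda+2e$ on $Q(r/2)$. The gradient estimate for $q$ bounds the oscillation on $\bar Q(r/\lambda)$ by $CA/\lambda+4\eta A$. This is at most $\frac12\lambda^{-0.9}A$ for $\lambda$ large and $\eta$ small. ∎

Now let $\ell$ be a large power of two and let $J$ be a large integer with $\lambda^J\le\ell$. Set
$$w=\ell^{2/3},\qquad r_j=\lambda^j\ell,\qquad\Lambda=\lambda^J,\qquad f_1=\Lambda^{0.8}w/r_J^2.$$
A quantity is *negligible* if it is at most $\exp(-cw^2/\log^2\ell)$. A sum of polynomially many negligible quantities is negligible. Downward induction on $j$ gives the following.

**Corollary 4.4.** *Let $K\ge2$ and $A_j=K\lambda^{0.9j}w$. Suppose that $\varphi$ passes $\mathcal T(r_j,A_j)$ for $i<j\le J$, that $|\varphi|\le A_J$ on $\bar Q(r_J)$, and that $|\varphi_x|\le w$ for some $x\in Q(\ell)$. Then $|\varphi|\le A_i$ on $\bar Q(r_i)$.*

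We have $\|G_{Q(r_j)}f_1\|\le C\lambda^{0.8j}w$ for $j\le J$. Hence, for $K$ large, Lemma 4.2 shows that the tests of $\mathcal T(r_j,A_j)$ are all $f_1$-reliable outside an event of probability
$$C\exp(-cK^3\lambda^{0.7j}).\tag{4.1}$$

A trap is created by a patch of attractive field placed well above it. A wall at the height of the trap is too flat to touch the patch, but it gains much by jumping onto it.

**Proposition 4.5.** *There are a constant $m$, a deterministic shift $\omega$ of the white noise with $\|\omega\|_2\le C$, and events $\mathcal G_1,\dots,\mathcal G_J$ with the following properties.*

*(i) $\mathcal G_j$ is determined by the columns in $Q(r_j)$. Moreover $\mathbb P(\mathcal G_j^c)\le Ce^{-c\lambda^{0.7j}}$ and $\mathbb P(\bigcap_j\mathcal G_j)\ge\frac12$.*

*(ii) Suppose that $J\ge m$ and $W-\omega\in\bigcap_j\mathcal G_j$. Then for all $U\supset Q(r_J)$, all $b$ and all $|g|\le f_1$, the event*
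$$E=\big\{|\varphi|\le\Lambda^{0.9}w\text{ on }\bar Q(r_J),\ \ |\varphi_x|\le w\text{ for some }x\in Q(\ell)\big\}$$
*has negligible $\mu_U^{b,g}$-probability.*

When $W-\omega\in\bigcap_j\mathcal G_j$, we say that there is a *trap* at $(0,0)$. Traps at $(z,y)\in\mathbb Z^2\times\mathbb R$ are defined by translation.

*Proof.* We choose $\kappa$ small, then $m$ large, then $K$ large. Put $a=K\lambda^{0.9m}$ and $g_0=\kappa aw/\ell^2$. Let $\omega_x(z)=g_0/\theta$ for $x\in Q(\ell)$ and $z\in[aw+1,2aw-1]$, and let $\omega=0$ elsewhere. Since $w^3=\ell^2$, we have $\|\omega\|_2^2\le4\kappa^2a^3/\theta^2$.

The shift adds to the field a force $\pi\in[0,g_0]$ supported in $Q(\ell)\times[aw,2aw]$. Its potential
$$\Pi(\varphi)=\sum_x\int_0^{\varphi_x}\pi_x(y)\,dy$$
is nonnegative and increasing. It vanishes if $\varphi\le aw$ on $Q(\ell)$. It is at least $\kappa a^2w^2$ if $\varphi\ge2aw$ on $Q(\ell)$.

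Let $\mathcal G_j$ be the event that:

1. the tests $\mathcal T(r_j,\frac a2\lambda^{0.9j}w)$ are $(f_1+g_01_{Q(\ell)})$-reliable;
2. the tests $\mathcal T(r_j,K\lambda^{0.9j}w)$ are $f_1$-reliable.

Lemma 4.2 applies to the first family if $\kappa$ is small, independently of $m$ and $K$. Indeed,
$$\|G_{Q(r_j)}g_01_{Q(\ell)}\|\le C\kappa aw(1+j).$$
For $j=m$ we add the requirement
$$\mu_{Q(r_m)}^{-aw,-f_1}\big(e^{\beta\Pi}\big)\ge\tfrac12e^{\beta\kappa a^2w^2/2}.\tag{4.2}$$

We check that (4.2) is likely. Shear by $-aw-G_{Q(r_m)}f_1$, which is at least $-2aw$. This gives a measure $\mu^\circ$ with zero boundary condition and zero force. Let $\chi$ be the capacitary potential of $Q(\ell)$ in $Q(r_m)$. Then
$$\mathcal E(\chi,\chi)=\sum_{Q(r_m)}|\Delta\chi|\le C/m.$$
Put $s=5aw\chi$. If $\|\varphi-s\|\le aw$, the original heights are at least $2aw$ on $Q(\ell)$. Substitute $\varphi=s+\xi$, and define $\Phi$ by the Gaussian weight restricted to $\|\xi\|\le aw$. We obtain
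$$\mu^\circ(\|\varphi-s\|\le aw)\ge e^{-C\beta a^2w^2/m}\,e^{\beta[\Phi(s)-\Phi(0)]}\,\mu^\circ(\|\varphi\|\le aw).$$
Choose $m$ with $C/m\le\kappa/4$. By Lemma 3.1 and Proposition 3.2(a), outside an event of probability $C\exp(-c\kappa^2a^3/\lambda^{2m})$ we have $\Phi(s)-\Phi(0)\ge-\kappa a^2w^2/4$ and $\mu^\circ(\|\varphi\|\le aw)\ge\frac12$. This gives (4.2). Together with (4.1), it proves (i) for $K$ large.

For (ii), write $\mu=\mu_U^{b,g}$. Let $\nu$ be the same measure in the field $W-\omega$, so that $d\mu=e^{\beta\Pi}d\nu/\nu(e^{\beta\Pi})$.

In the field $W-\omega$, the measure $\mu$ has extra force $g+\pi$. The first family of tests and Corollary 4.4 show that on $E$, up to a negligible $\mu$-probability, $\varphi\le aw/2$ on $Q(\ell)$. There $\Pi=0$. Therefore
$$\mu(E)\le\text{negligible}+\nu(E)/\nu(e^{\beta\Pi}).$$

Let $E'=\{\varphi\ge-aw\text{ on }\partial Q(r_m)\}$. The second family and Corollary 4.4, with $i=m$, give $\nu(E)\le\text{negligible}+\nu(E')$. By monotonicity and (4.2),
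$$\nu(e^{\beta\Pi})\ge\max\big(1,\ \tfrac12\nu(E')e^{\beta\kappa a^2w^2/2}\big).$$
Hence $\mu(E)$ is negligible. ∎

## 5 Proof of Theorems

The theorems follow from two finite volume statements. The first says that a wall can stay below its boundary values for a time $\tau$. Let $I=[-R,R)^2\cap\mathbb Z^2$, which we call the inner square of $Q(2R)$.

**Proposition 5.1.** *There is an integer $n_0\ge2$ with the following property. For every $\varepsilon>0$ and every small enough $f$, there are an integer $R$ and a number $1\le h\le Cf^{-1/2}\log^{0.6}(1/f)$ such that the solution $\psi$ of (2.2) in $Q(2R)$, with initial value $-n_0h$ and boundary value $0$, fails with probability at most $\varepsilon$. Here "fails" means that, by time $\tau$, either $\psi$ reaches $-h$ somewhere in $I$, or some height leaves the interval $(-(n_0+2)h,2h)$.*

The second says that a wall follows a slowly moving boundary. Fix $A=10^4$. Let $\psi$ solve (2.2) in $Q(R)$ with force $g$, initial value $0$ and boundary value $vt$. We say that $\mathcal P(R,v,g,e)$ holds if
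$$\mathbb P\big(\psi_x(t)\ge vt-e\ \text{ for all }x\in Q(R),\ t\le R^3/v\big)\ge1-R^{-A}.$$

**Proposition 5.2.** *If $L$ is a large power of two, then $\mathcal P(L/2,v_0,0,e_0)$ holds with*
$$v_0=\exp(-2L^{4/3}\log^8L),\qquad e_0=3L^{2/3}\log^6L.$$

**Proof of Theorem 2.2 and of the upper bound in (2.3).** Cover the torus by translates $I_i$ of $I$ with bounded overlap. Call $i'$ a neighbor of $i$ if $I_{i'}$ meets the closed square of radius $2R$ that corresponds to $I_i$. Each $i$ is its own neighbor.

The *block* $(i,k)$ is the process of Proposition 5.1, translated to $i$ and raised by $(k+1)h$. Let $p(i,k)$ be its probability of failing, given the field. It depends only on the white noise in a box of side $4R$ and height at most $Ch$. Also $\mathbb Ep(i,k)\le\varepsilon$.

Let $T(i,k)$ be the first time at which $\max_{I_i}\varphi^N\ge kh$. Starting from $(i_0,K)$ with $0\in I_{i_0}$, we build a path backward in time. At $(i,k)$ with $k\ge n_0$ there are two cases.

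- *Up step.* If $T(i',k+1)<T(i,k)$ for some neighbor $i'$, move to $(i',k+1)$.
- *Down step.* Otherwise move to a neighbor $(i',k+1-n_0)$ with the smallest time, and call that time $S(i,k)$.

We stop when $k<n_0$. The times strictly decrease, so the path is finite and self-avoiding.

In a down step, $\varphi^N$ lies below the block $(i,k)$, started at time $S(i,k)$, until time $T(i,k)$. So either $T(i,k)-S(i,k)\ge\tau$, or the block fails during $[S(i,k),T(i,k)]$.

Suppose that $T(i_0,K)\le t$ with $K\ge4n_0(1+t/\tau)$, and let $n$ be the length of the path. The number of down steps is at least $n/n_0$ and at least $K/(2n_0)$. At most $t/\tau$ of them last a time $\tau$, so at least $n/(2n_0)$ blocks fail. Among these we can select $cn$ blocks that depend on disjoint parts of the white noise.

Fix the path and the selection. The failures occur in a prescribed order, during time intervals with disjoint interiors that start at stopping times. By the strong Markov property, their probability given the field is at most $\prod p(i,k)$. The mean of this product is at most $\varepsilon^{cn}$. There are at most $C^n$ choices of path and selection. For $\varepsilon$ small we conclude that
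$$\mathbb P(\varphi_0^N(t)\ge Kh)\le\sum_{n\ge K/(2n_0)}(C\varepsilon^c)^n\le2e^{-K/(2n_0)}.$$

Hence $\mathbb E\max(\varphi^N_0(t),0)\le Ch(1+t/\tau)$. This gives (2.4) and the upper bound in (2.3).

At zero force, $\varphi^N$ is symmetric in law and lies below the solution with any positive force. Choosing $f$ with $\tau(f)=t$ in (2.4) gives (2.5). ∎

For the lower bound we propagate $\mathcal P$ to all scales. A finite size criterion of this kind was obtained for a different model in [2].

**Lemma 5.3.** *Let $R$ be large, $g\ge0$, $1\le e\le R$ and $\exp(-R^{3/2})\le v\le1$. If $\mathcal P(R,v,g,e)$ holds, then $\mathcal P(R',v',g',R')$ holds for every integer $R'\in[R^5,R^{25}]$, where*
$$v'=(1-4e/R^3)\,v,\qquad g'=g+16e/R^2.$$

*Proof.* Let $\psi$ be the process at scale $R'$. For $X\subset Q(R')$ with $|X|\le49$, let $\mathcal N(X)$ be the set of sites of $Q(R')$ within distance $2R$ of $X\cup\partial Q(R')$. Define
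$$u=-R\,G_{Q(R')}1_{\mathcal N(X)},\qquad b(x,t)=u_x+v't-2e.$$
Then $\Delta u=R1_{\mathcal N(X)}$ and $-CR^3\log R\le u\le0$. It suffices to show that, with probability at least $1-R'^{-A}$, there is an $X$ for which $\psi>b$ up to time $R'^3/v'$.

*Local events.* Let $T=R^3/(2v)$, so that $(v-v')T=2e$. For $z$ with $Q(z,R)\subset Q(R')$ and $j\ge0$, set
$$q_y=b(y,jT)-4e\,|y-z|_2^2/R^2.$$
Consider the process $\chi$ of $\mathcal P(R,v,g,e)$ in $Q(z,R)$, in the potential $V^q$, started at time $jT$. Consider also one extra process, started at time $0$, with $q_y=u_y-4e|y-z|_2^2/R^2$.

Call $z$ bad if, for some $X$, one of these processes violates the event in $\mathcal P(R,v,g,e)$. There are at most $R'^{150}$ processes to consider, so by shear $z$ is bad with probability at most $R'^{150}R^{-A}$. Sites at distance more than $2R$ are bad independently. The probability of finding $50$ bad sites at mutual distances more than $2R$ is therefore at most
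$$\big(R'^{153}R^{-A}\big)^{50}\le\tfrac12R'^{-A}.$$
Off this event, choose $X$ so that $\mathcal N(X)$ contains all bad sites.

Outside a further event of probability $CR'^6v^{-1}e^{-cR^2}\le\frac12R'^{-A}$, the following also hold for all $z\in Q(R')$:
$$|F_z(y)|\le R/4\quad\text{for }|y|\le2R'^3,\tag{5.1}$$
$$\sqrt{2/\beta}\,\big(B_z(t)-B_z(s)\big)>-R/16-(t-s)R/4\quad\text{for }s<t\le R'^3/v'.\tag{5.2}$$

Suppose that $\psi$ first meets $b$ at time $t_*$, at a site $z$.

*Case $z\in\mathcal N(X)$.* Put $Y=\psi-b$. Then $Y_z(0)\ge R/4$. Before $t_*$ we have $\Delta\psi_z\ge R-4Y_z$. By (5.1), the drift of $Y_z$ is at least $R/4$ whenever $Y_z\le R/16$. Applying (5.2) from the last time at which $Y_z=R/16$, we get $Y_z(t_*)>0$. This is a contradiction.

*Case $z\notin\mathcal N(X)$.* If $t_*\ge T$, choose $j$ with $t_*-jT\in[T,2T]$. Since $\Delta q\ge-16e/R^2$, the process $q+\chi$ solves (2.2) with a force at most $g'$. At time $jT$ it lies below $b$. On $\partial Q(z,R)$ it stays below $b$ until $t_*$, because $(v-v')2T=4e$. By monotonicity,
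$$\psi_z(t_*)\ge b(z,jT)+v(t_*-jT)-e\ge b(z,t_*)+e,$$
again a contradiction. If $t_*<T$, the extra process gives the same conclusion. Indeed, it starts below $0$, and on $\partial Q(z,R)$ it stays below $u-4e+vt\le b$ for $t\le T$. ∎

**Proof of the lower bound in (2.3).** Start from Proposition 5.2 with $R_0=L/2$, and apply Lemma 5.3 along $R_{k+1}=R_k^5$. The speeds stay above $v_0/2$. The forces stay below
$$\frac{16e_0}{R_0^2}+\sum_{k\ge1}\frac{16}{R_k}\le CL^{-4/3}\log^6L.$$
Let $L$ be the smallest large power of two for which this is at most $f/2$. Then $\log(1/v_0)\le Cf^{-1}\log^{14}(1/f)$. The intervals $[R_k^5,R_k^{25}]$ cover all large integers. So for every large $R$, the property $\mathcal P(R,v,g,R)$ holds with some $v\in[v_0/2,v_0]$ and some $g\le f/2$.

We need a rough bound on $\varphi^N$, uniform in $N$. We have $|F_x(y)|\le X_x(1+|y|)^{1/100}$, where the $X_x$ are identically distributed and have all moments. Let $M_p(t)=\sup_{s\le t}\|\varphi_0^N(s)\|_{L^p}$. Duhamel's formula, translation invariance and Hölder's inequality give
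$$M_p(t)\le C_p(1+t)\big(1+M_p(t)\big)^{1/100}.$$
Thus $M_p(t)\le C_p(1+t)^{1.02}$. By (2.2), the same bound holds for the supremum over a unit time interval.

Fix $f$, let $t$ be large, and put $R=\lceil t^{2/3}\rceil$. With probability at least $1-t^{-2}$, we have $\varphi^N\ge-t^{1.2}$ on $\bar Q(R)\times[0,t]$.

Let $q_y=-f|y|_2^2/8$, and let $\chi$ be the process of $\mathcal P(R,v,g,R)$ in the potential $V^q$. Then $q+\chi$ solves (2.2) with force $g+f/2\le f$. It starts below $0$. On $\partial Q(R)$ it stays below $t-fR^2/8\le-t^{1.2}$. Hence $\varphi_0^N(t)\ge vt-R$ with probability at least $1-2t^{-2}$.

By the Cauchy–Schwarz inequality, the complementary event contributes $o(t)$ to the mean. Therefore $v^-(f)\ge v_0/2$. ∎

## 6 The metastable state

In this section we prove Proposition 5.1. We use the notation of Section 4.

**Choice of the parameters.** Choose $J$ so that $\log^3\ell\le\Lambda<\lambda\log^3\ell$, and set
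$$R=r_J,\qquad J_0=\lfloor J/1000\rfloor,\qquad D=\lambda^{2J_0}\le\Lambda^{0.002},\qquad H_*=\Lambda^{0.85}w.$$
Divide $I$ into *cells*, which are half-open squares of side $2D\ell$. A *level* is a height $y\in2w\mathbb Z$ with $|y|\le H_*$. Define
$$f_2=\frac{f_1|Q(\ell)|}{4(2D\ell)^2}\asymp\frac{f_1}{D^2}.$$

For $0\le f\le c_*f_2$, let $u=G_{Q(2R)}(f-f_21_I)$. The function $G_{Q(2R)}1_I$ is at least $cR^2$ on $I$ and at most $CR^2$ everywhere. So we can fix $c_*$, a constant $n_0$, and $h=cf_2R^2$ such that
$$u\le-2h\ \text{ on }I,\qquad-(n_0-1)h\le u\le h\ \text{ on }Q(2R).\tag{6.1}$$
Note that $c\Lambda^{0.796}w\le h\le C\Lambda^{0.8}w$.

Given $f$, let $\ell$ be the largest power of two with $f\le c_*f_2$. Then $w^2\asymp f^{-1}\Lambda^{-1.2}D^{-2}$. This gives the bound on $h$ in Proposition 5.1. It also gives
$$\log\tau=o\big(w^2/\log^2\ell\big).\tag{6.2}$$

**Step 1: the traps are dense.** By the Cameron–Martin formula and the Cauchy–Schwarz inequality, every event $\mathcal A$ satisfies
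$$e^{-\|\omega\|_2^2}\,\mathbb P(\mathcal A)^2\le\mathbb P(W-\omega\in\mathcal A)\le\big(e^{\|\omega\|_2^2}\,\mathbb P(\mathcal A)\big)^{1/2}.$$
Each cell contains $D$ disjoint squares $Q(z,r_{J_0})$. Fix a level $y$. The conditions with $j\le J_0$ for a trap at $(z,y)$ hold independently for these $z$, each with probability at least a positive constant. The conditions with $j>J_0$ fail with probability at most $C\exp(-c\lambda^{0.7J_0})$.

There are at most $\Lambda^C$ pairs $(z,y)$. So, with probability tending to one as $\ell\to\infty$, every cell has a trap at every level. We choose one for each cell and level.

By (4.1), we may also assume that the tests $\mathcal T(r_j,K\lambda^{0.9j}w)$ with $j>2J_0$ are $f_1$-reliable in the field $W$, when translated to the center of any cell and to any level. Finally, we assume the events of Proposition 3.2(a) for the finitely many shears of $Q(2R)$ used below. All these events have probability tending to one. We now fix the field.

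**Step 2: the modified measure.** Let $0\le\zeta\le1$ be smooth, supported in $[-\frac12,\frac12]$, with $\int\zeta=\frac12$. Define a backward force by
$$k_x(y')=f_1\sum_{(z,y)}1_{Q(z,\ell)}(x)\,\zeta\Big(\frac{y'-y}{w}\Big),$$
where the sum is over the chosen traps. Then $0\le k\le f_1$. Set
$$\tilde\mu=\mu_{Q(2R)}^{0,\,f-k},\qquad\bar\mu=\mu_{Q(2R)}^{0,\,f-f_21_I}.$$

Both extra forces are bounded by $f_1$. So both measures lie between $\mu^{0,-f_1}_{Q(2R)}$ and $\mu^{0,f_1}_{Q(2R)}$. By shear and Proposition 3.2(a), they satisfy $\|\varphi\|\le C\Lambda^{0.8}w\le H_*-2w$ up to a negligible probability.

Proposition 4.5 now gives
$$\tilde\mu\big(|\varphi_x-y|\le w\text{ for some chosen trap }(z,y)\text{ and some }x\in Q(z,\ell)\big)\ \text{ is negligible}.\tag{6.3}$$

Let $\mathcal R$ be the set of profiles with $\|\varphi\|\le H_*-2w$ whose oscillation on each cell is at most $2KDw$. Apply Corollary 4.4 at the center of each cell, at the level closest to the height there. It shows that $\mathcal R^c$ is negligible under both $\tilde\mu$ and $\bar\mu$.

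**Step 3: the traps act as a uniform force.** Each trap that the wall has completely passed costs $f_1|Q(\ell)|w/2$, and the levels are spaced by $2w$. For $\varphi\in\mathcal R$, at most $CD$ traps in each cell are partly passed. By the definition of $f_2$,
$$\Big|\sum_x\int_0^{\varphi_x}k_x(y)\,dy-f_2\sum_{x\in I}\varphi_x\Big|\le Cf_2R^2Dw\le ChDw\qquad\text{on }\mathcal R.$$
By shear and Proposition 3.2(a), $\bar\mu(\|\varphi-u\|>h/2)\le\exp(-ch^2/\log^2\ell)$. Since $\bar\mu(\mathcal R)\ge\frac12$, we obtain
$$\tilde\mu(\|\varphi-u\|>h/2)\le\tilde\mu(\mathcal R^c)+2\exp\big(ChDw-ch^2/\log^2\ell\big).\tag{6.4}$$
This is negligible, because $h/(Dw)\ge c\Lambda^{0.79}\gg\log^2\ell$.

**Step 4: the dynamics.** Let $\tilde\varphi$ be the stationary process with law $\tilde\mu$. Apply Lemma 3.3 with (6.2), (6.3) and (6.4). With probability tending to one, up to time $\tau$, this process stays within $h/2+1$ of $u$ and never meets the support of $k$. On that event it solves (2.2) with the constant force $f$.

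By (6.1), $\tilde\varphi$ starts above $-n_0h$. So $\psi\le\tilde\varphi$ up to time $\tau$. In particular $\psi<-h$ on $I$, and $\psi<2h$ everywhere.

For the bound from below, use the stationary process with boundary value $-(n_0+1)h$ and zero force. By Proposition 3.2(a) and Lemma 3.3, with probability tending to one it stays within $h/2+1$ of this value up to time $\tau$. It then starts below $\psi$ and remains below it. Thus $\psi>-(n_0+2)h$. This proves Proposition 5.1. ∎

## 7 Appendix: The Poincaré inequality

In this section we prove Proposition 5.2. Let $L=2^n$, $Q=\{1,\dots,L-1\}^2$ and $\mu=\mu_Q^{0,0}$.

We use the hierarchical basis [28]. A site $z\in Q$ has level $k$ if $z\in2^k\mathbb Z^2\setminus2^{k+1}\mathbb Z^2$. Its hat function is
$$e_z(x)=\prod_{i=1}^2\max\big(1-2^{-k}|x_i-z_i|,\,0\big).$$
Every profile is uniquely of the form $\varphi=\sum a_ze_z$. The coefficient $a_z$ is $\varphi_z$ minus the average of $\varphi$ over the two or four nearest points of $2^{k+1}\mathbb Z^2$. Define
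$$H_k=2^{k/2}L^{1/6}\log^2L,\qquad S=\{\varphi:\ |a_z|\le H_k\text{ for every }z\text{ of level }k\}.$$
Summing geometric series over the levels, every $\varphi\in S$ satisfies
$$|\varphi_x-\varphi_y|\le CH_k\ \text{ if }|x-y|\le2^k,\qquad\|\varphi\|\le H:=CH_n.\tag{7.1}$$

**Proposition 7.1.** *Outside an event of probability $e^{-c\log^2L}$, every smooth function $\mathcal F$ satisfies*
$$\operatorname{Var}_{\mu(\cdot|S)}\mathcal F\le\exp\big(L^{4/3}\log^8L\big)\,\mu\big(|\nabla\mathcal F|^2\,\big|\,S\big).$$

*Proof.* We may assume that $|F_x(y)|\le\log^2L$ and $|V_x(y)|\le H^{1/2}\log L$ for all $x\in Q$ and $|y|\le3H$.

**Step 1: the free energy of a dyadic square.** Let $B$ be a closed dyadic square of side $r=2^m$, with interior $B^\circ$. On $B$, write $\varphi\in S$ as
$$\varphi=\xi+u,\qquad u=u_m+\sum_{k<m}u_k.$$
The three parts are as follows.

- $\xi$ is the sum over $z\in B^\circ$. It vanishes on the boundary of $B$.
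- $u_m$ collects the levels $k\ge m$. It is bilinear on $B$.
- For $k<m$, $u_k$ collects the sites of level $k$ on the boundary of $B$. It involves at most $Cr2^{-k}$ coefficients and is supported on at most $Cr2^k$ sites.

Let $\mathcal E_B$ be the sum over the edges of $B$, with weight $\frac12$ for the boundary edges. For $k\le m$,
$$\mathcal E_B(u_k,u_k)\le Cr2^{-k}H_k^2\le CL^{4/3}\log^4L.$$
We have $\mathcal E_B(u_m,\xi)=0$, because $u_m$ is harmonic. For $k<m$, we have $\sum_x|\Delta e_z(x)|\le C$, and (7.1) gives $|\xi|\le CH_k$ on the support of $u_k$. Hence $|\mathcal E_B(u_k,\xi)|\le Cr2^{-k}H_k^2$. Summing over $k$,
$$|\mathcal E_B(\varphi,\varphi)-\mathcal E_B(\xi,\xi)|\le CL^{4/3}\log^6L.\tag{7.2}$$

Let $\Phi_B(u)$ be as in Lemma 3.1, with $U=B^\circ$ and with the weight $e^{-\beta\mathcal E_B(\xi,\xi)/2}$ on the allowed coefficients of $\xi$. We claim that, outside an event of probability $e^{-c\log^2L}$,
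$$|\Phi_B(u)-\Phi_B(0)|\le CL^{4/3}\log^3L\quad\text{for all }B\text{ and all allowed }u.\tag{7.3}$$

We remove $u_0,u_1,\dots,u_m$ one at a time, as in the coarse graining of [15]. First round all the parameters to multiples of $L^{-10}$, which changes $\Phi_B$ by at most $1$. Before step $k$, the remaining function has at most $\exp(Cr2^{-k}\log L)$ possible values. Step $k$ changes it on at most $Cr2^k$ sites. By Lemma 3.1, $\Phi_B$ changes by more than $rH^{1/2}\log L$ with probability at most $4\exp(-cr2^{-k}\log^2L)$. A union bound gives (7.3).

**Step 2: recursion.** We work in the coordinates $(a_z)$. Let $C_m$ be the largest Poincaré constant of the law of $(a_z)_{z\in B^\circ}$ under $\mu(\cdot|S)$, over all $B$ of side $2^m$ and all allowed values of the other coefficients. We have $C_0=0$.

Let $X$ be the set of sites of $B^\circ$ on the two midlines. Given $a_X$, the interiors of the four children of $B$ are independent. By tensorization, their joint law has Poincaré constant at most $C_{m-1}$.

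The marginal law of $a_X$ lives on a product of intervals. Apply (7.2) and (7.3) to the four children, and use the bound on $V$ at the sites of $X$. They show that the logarithm of its density has oscillation at most $CL^{4/3}\log^6L$. Comparing with the uniform measure, its Poincaré constant is at most $\exp(CL^{4/3}\log^6L)$.

We combine the two bounds as in [17]. Let $\bar{\mathcal F}$ be the conditional mean of $\mathcal F$ given $a_X$, and let $\mathcal H$ be the Hamiltonian. The range of the other coefficients does not depend on $a_X$, so
$$\nabla_X\bar{\mathcal F}=E[\nabla_X\mathcal F\,|\,a_X]-\beta\operatorname{Cov}(\mathcal F,\nabla_X\mathcal H\,|\,a_X).$$
On $S$ we have $|\nabla_X\mathcal H|\le L^C$. The squared covariance is therefore at most $L^CC_{m-1}E[|\nabla\mathcal F|^2\,|\,a_X]$. Decomposing the variance, we find
$$C_m\le\exp\big(CL^{4/3}\log^6L\big)\,(1+C_{m-1}).$$
Hence $C_n\le\exp(CL^{4/3}\log^7L)$. Returning to the coordinates $(\varphi_x)$ costs a factor $L^C$. ∎

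**Proof of Proposition 5.2.** Set $t_0=1/v_0$ and $H'=L^{2/3}\log^6L$. For $0\le j\le L^3$, define
$$b_j=j-H',\qquad\mu_j=\mu_Q^{b_j,0},\qquad S_j=b_j+S.$$
By shear, Propositions 3.2 and 7.1 hold for all these measures outside an event of probability $e^{-c\log^2L}$. We fix the field off this event.

By Proposition 3.2(b), $\mu_{j+1}(S_{j+1}^c)\le e^{-cL^{1/3}}$. The same bound holds for $\mu_j(S_{j+1}^c)$, because changing the boundary value by $1$ changes each coefficient by at most $1$.

The density $d\mu_j/d\mu_{j+1}$ is proportional to $\exp(-\beta\sum(\varphi_x-b_{j+1}))$, where the sum is over the edges joining a site $x\in Q$ to $\partial Q$. By (7.1), it is at most $2\exp(CLH_0)$ on $S_{j+1}$, and $LH_0=L^{7/6}\log^2L$.

Let $P_t$ be the semigroup with boundary value $b_{j+1}$. Let $\mathcal F=P_{t_0}\mathcal F_0$ with $0\le\mathcal F_0\le1$. By the spectral theorem, $\mu_{j+1}(|\nabla\mathcal F|^2)\le\beta/t_0$. Compare both $\mu_j(\mathcal F)$ and $\mu_{j+1}(\mathcal F)$ with $\mu_{j+1}(\mathcal F|S_{j+1})$. Proposition 7.1 gives
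$$|\mu_j(\mathcal F)-\mu_{j+1}(\mathcal F)|\le2e^{-cL^{1/3}}+Ce^{CLH_0}\Big(\frac{\exp(L^{4/3}\log^8L)}{t_0}\Big)^{1/2}\le3e^{-cL^{1/3}}.$$
Thus $\mu_jP_{t_0}$ is within $3e^{-cL^{1/3}}$ of $\mu_{j+1}$ in total variation.

Let $\chi$ start with law $\mu_0$ and evolve with zero force, with boundary value $b_{j+1}$ during $[jt_0,(j+1)t_0)$. At each time $jt_0$ its law is within $3L^3e^{-cL^{1/3}}$ of $\mu_j$.

During the $j$-th interval, $\chi$ lies above the process that has the same starting point and boundary value $b_j$. That process is stationary, up to the error just found. By Proposition 3.2(a),
$$\mu_j(\|\varphi-b_j\|>H')\le\exp\big(-cL^{4/3}\log^{10}L\big),$$
which is much smaller than $1/t_0$. By Lemma 3.3, $\chi\ge b_j-H'-1\ge v_0t-3H'$ during all the intervals, except with probability $e^{-cL^{1/3}}$.

Finally, $\chi(0)\le0$ except with a still smaller probability, and the boundary value of $\chi$ never exceeds $v_0t$. So $\chi$ lies below the process in the definition of $\mathcal P(L/2,v_0,0,e_0)$. The total exceptional probability is at most $e^{-c\log^2L}\le(L/2)^{-A}$. ∎
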